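# The Smoluchowski–Kramers limit of the hyperbolic Φ⁴₃ model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the renormalized cubic damped wave equation on $\mathbb T^3$, with mass $\varepsilon^2$, space-time white noise and Gibbs initial data. We prove that it converges to the parabolic $\Phi^4_3$ model as $\varepsilon\to0$, for every coupling constant and uniformly in the ultraviolet cutoff. For small $\gamma>0$, the error in $\mathcal C^{-1/2-\gamma}$ is $\varepsilon^{\gamma+o(1)}$, with a matching lower bound. We also construct global stationary martingale solutions of the damped wave equation without cutoff.

## 1. Introduction

### 1.1 The problem and earlier work

The Smoluchowski–Kramers approximation replaces a stochastic damped wave equation with small mass by a stochastic heat equation. We prove it for

$$\varepsilon^2\partial_t^2u+\partial_tu+(1-\Delta)u+\lambda u^3-\infty\cdot u=\sqrt2\,\xi\qquad\text{on }\mathbb T^3,\tag{1}$$

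where $\xi$ is space-time white noise and $\lambda>0$. This is the canonical stochastic quantization [RSS] of the $\Phi^4_3$ measure. The best previous results known to me are the following.

- **Function-valued solutions.** Convergence goes back to Cerrai and Freidlin [CF]. For Lipschitz nonlinearities and solutions of regularity just below $\beta\in(0,1]$, Bréhier and Lei [BL] obtained every strong order below $\beta$. Under further smoothness assumptions they obtained every weak order below $\min(2\beta,1)$. This covers white noise only in dimension one.
- **Dimension two.** Fukuizumi, Hoshino and Inui [FHI] and Zine [Z] proved convergence for renormalized equations with white noise. See also [CLL].
- **Dimension three.** The case $\varepsilon=0$ of (1) was solved in [H, CC, MW]. Bringmann, Deng, Nahmod and Yue [BDNY] constructed the Gibbs dynamics of the cubic wave equation without damping or noise. Stochastic wave equations have been treated with a quadratic nonlinearity [OOT] or smoother noise [OWZ]. The construction of the dynamics (1) for $\varepsilon>0$ is recorded as open in [BDL], and I know of no result on its small-mass limit.

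### 1.2 Setting

Give $\mathbb T^3$ its normalized measure. Write $A=1-\Delta$ and $\langle n\rangle^2=1+|n|^2$. We identify Fourier multipliers with their symbols.

Fix a smooth nonincreasing $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Put $S_M(n)=\chi(|n|/M)$, $S_\infty=1$ and $f_M=S_Mf$. The ultraviolet cutoff is $N$, and $\Pi=S_N^2$. For $1\le M\le\infty$ set

$$a_M=\sum_n\frac{S_M(n)^2\Pi(n)}{\langle n\rangle^2},\qquad b_M=\sum_{n_1+n_2+n_3=0}\ \prod_{i=1}^3\frac{S_M(n_i)\Pi(n_i)}{\langle n_i\rangle^2},$$

$$R_M(u)=\lambda(u_M^3-3a_Mu_M)+(6\lambda^2b_M+m_N)u_M,\qquad R=R_\infty .$$

Here $m_N\to m\in\mathbb R$. Thus $R$ is the cubic nonlinearity with the standard counterterms, which do not depend on $\varepsilon$.

Let $W$ be a cylindrical Wiener process. On the finite-dimensional range of $S_N$, consider

$$du=\varepsilon^{-1}v\,dt,\qquad dv=-\varepsilon^{-2}v\,dt-\varepsilon^{-1}(Au+\Pi R(u))\,dt+\sqrt2\,\varepsilon^{-1}S_N\,dW,\tag{2}$$

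$$d\bar u=-(A\bar u+\Pi R(\bar u))\,dt+\sqrt2\,S_N\,dW.\tag{3}$$

These are the images under $S_N$ of finite-dimensional Langevin equations. They preserve $\mu_N\otimes\mathcal N(0,\Pi)$ and $\mu_N$ respectively, where

$$\mu_N(du)\propto\exp\Big(-\int\Big[\tfrac\lambda4u^4+\tfrac12(6\lambda^2b_\infty-3\lambda a_\infty+m_N)u^2\Big]\Big)\,\mathcal N(0,\Pi A^{-1})(du).$$

We use one result about these measures [BG, Theorem 1]. For the standard counterterms and small $\kappa>0$, the integral $\int e^{-f}d\mu_N$ has a finite positive limit for every continuous $f$ of linear growth on $\mathcal C^{-1/2-\kappa}$. Here $\mathcal C^\alpha=B^\alpha_{\infty,\infty}$, with norm $\|\cdot\|_\alpha$. In particular $\mu_N$ converges to the $\Phi^4_3$ measure $\mu$, and

$$\sup_N\int\|u\|_{-1/2-\kappa}^p\,d\mu_N<\infty\qquad\text{for all }p<\infty,\ \kappa>0.\tag{4}$$

We fix any sequence $m_N$ with these properties. For definiteness we take $\varepsilon\le1$. Any other fixed upper bound works equally well.

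### 1.3 Results

Let $(u^{\varepsilon,N},v^{\varepsilon,N})$ solve (2) with initial law $\mu_N\otimes\mathcal N(0,\Pi)$. Let $\bar u^N$ solve (3) with the same noise and the same initial position.

**Theorem 1.** There is an absolute constant $\gamma_0>0$ such that, for all $\lambda,T,\kappa>0$ and $0<\gamma\le\gamma_0$,

$$\lim_{\varepsilon\to0}\ \sup_N\ \mathbb P\Big(\sup_{t\le T}\|u^{\varepsilon,N}(t)-\bar u^N(t)\|_{-1/2-\gamma}>\varepsilon^{\gamma-\kappa}\Big)=0.\tag{5}$$

The exponent $\gamma$ is sharp:

$$\lim_{\varepsilon\to0}\ \sup_{N\ge1/\varepsilon}\ \mathbb P\Big(\|u^{\varepsilon,N}(T)-\bar u^N(T)\|_{-1/2-\gamma}<\varepsilon^{\gamma+\kappa}\Big)=0.\tag{6}$$

Let $\mathcal R_M$ denote $R_M$ with $\Pi=1$ and $m_N=m$.

**Theorem 2.** Fix $\varepsilon>0$. The laws of $(u^{\varepsilon,N},v^{\varepsilon,N},\bar u^N,W)$ are tight in

$$C(\mathbb R_+;\mathcal C^{-1/2-\kappa}\times\mathcal C^{-3/2-\kappa}\times\mathcal C^{-1/2-\kappa}\times\mathcal C^{-3/2-\kappa})$$

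for every $\kappa>0$. Every limit point $(u^\varepsilon,v^\varepsilon,\Phi,W)$ as $N\to\infty$ has the following properties.

1. The process $(u^\varepsilon,v^\varepsilon)$ is stationary, with marginal $\mu\otimes(\text{white noise})$.
2. It is a martingale solution of (1). That is, $W$ is a Wiener process in the joint filtration, $v^\varepsilon=\varepsilon\partial_tu^\varepsilon$, and
$$\big[u^\varepsilon+\varepsilon v^\varepsilon\big]_0^t+\int_0^tAu^\varepsilon\,ds+\lim_{M\to\infty}\int_0^t\mathcal R_M(u^\varepsilon)\,ds=\sqrt2\,W(t).\tag{7}$$
The limit is along dyadic $M$ and exists in $L^p(\Omega;H^{-4})$ for all $p<\infty$.
3. $\Phi$ is the solution of the parabolic $\Phi^4_3$ equation driven by $W$, with $\Phi(0)=u^\varepsilon(0)$.

For any choice of these limit points and $0<\gamma\le\gamma_0$,

$$\sup_{t\le T}\|u^\varepsilon(t)-\Phi(t)\|_{-1/2-\gamma}=\varepsilon^{\gamma+o(1)}\quad\text{in probability as }\varepsilon\to0.$$

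Theorem 1 extends immediately to initial laws with uniformly integrable densities with respect to equilibrium. The constant $\gamma_0$ given by the proof is small. We do not prove uniqueness for (7) at fixed $\varepsilon>0$, and the small-mass limit does not require it.

### 1.4 Method

The nonlinearity has no limit at a fixed time: each dyadic scale contributes an amount of order one to its variance. Our main estimate, Theorem 8, shows that after integration in time the contribution of scale $M$ is $O(M^{-c})$, uniformly in $\varepsilon$ and $N$.

Its proof uses a corrector built from the linear damped wave flow. Itô's formula reduces the estimate to fixed-time bounds under $\mu_N$ and to the same estimate at much finer scales. This gives a closed inequality, so no pathwise theory for the wave equation is needed.

We then combine this estimate with deterministic product bounds. They show that the low frequencies of $u-\bar u$ satisfy a parabolic paracontrolled equation, with a small error in $\mathcal C^{11/10}$. Since $11/10>1$, that equation is stable.

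Theorem 8 is in the spirit of the Boltzmann–Gibbs principle of Gonçalves and Jara [GoJ] and the Itô trick of Gubinelli and Jara [GuJ]. Correctors are classical in small-mass limits and also appear in [BL]. Sections 3 and 4 follow the standard parabolic theory [GIP, CC, MW, MWX]. We include their proofs because we need bounds that are uniform in two cutoffs.

## 2. Conventions

Constants may depend on $\lambda,T,\chi,(m_N)$ and on the exponents $p,\kappa$. They never depend on $\varepsilon$, $N$ or the dyadic numbers $k,K,L,M$. An exponent denoted by $C$ is an absolute constant. We write $|\cdot|_\infty$ for the spatial supremum norm and $\|\cdot\|_{L^p}$ for the $L^p(\Omega)$ norm.

Let $\Delta_1=S_1$ and $\Delta_k=S_k-S_{k/2}$. We use Bony's decomposition $fg=f\prec g+f\circ g+g\prec f$, where $f\prec g=\sum_{L\ge8}f_{L/8}\,\Delta_Lg$. The following facts are standard [BCD, GIP].

**(P1)** We have $\|f\prec g\|_\beta\lesssim|f|_\infty\|g\|_\beta$. The quantity $\|f\|_\alpha\|g\|_\beta$ controls $\|f\prec g\|_{\alpha+\beta}$ if $\alpha<0$, and $\|f\circ g\|_{\alpha+\beta}$ if $\alpha+\beta>0$. Also $\|f^2\|_\alpha\lesssim|f|_\infty\|f\|_\alpha$ for $\alpha>0$.

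**(P2)** If $0<\alpha<1$ and $\beta+\gamma<0<\alpha+\beta+\gamma$, then
$$\|(f\prec g)\circ h-f\,(g\circ h)\|_{\alpha+\beta+\gamma}\lesssim\|f\|_\alpha\|g\|_\beta\|h\|_\gamma.$$

**(P3)** If $|\partial^j\psi(\xi)|\lesssim\langle\xi\rangle^{-\sigma-|j|}$ for all $j$, then $\psi$ maps $\mathcal C^\beta$ to $\mathcal C^{\beta+\sigma}$. For $0<\alpha<1$,
$$\|\psi(f\prec g)-f\prec\psi g\|_{\alpha+\beta+\sigma}\lesssim\|f\|_\alpha\|g\|_\beta.$$

Put $\mathcal If(t)=\int_0^te^{-(t-s)A}f(s)\,ds$. Recall that $|e^{-tA}\Delta_kf|_\infty\lesssim e^{-ctk^2}|\Delta_kf|_\infty$.

At a given scale $M$, the notation $F=\mathcal O(E)$ means
$$\big\||F|_\infty\big\|_{L^p}\le C_{p,\kappa}M^\kappa E\qquad\text{for all }p<\infty,\ \kappa>0.$$
We write $F=\mathcal O_\alpha(E)$ for the same bound on $\|F\|_\alpha$.

Bernstein's inequality, interpolation and Kolmogorov's criterion give the following principle.

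**(S)** Let $f(t)$ be a random trigonometric polynomial of degree at most $M^C$. Suppose $\|f(t,x)\|_{L^p}\lesssim E$ for all $p,t,x$, where $E\ge M^{-C}$. Then $f(t)=\mathcal O(E)$. If also $\|f(t,x)-f(s,x)\|_{L^p}\lesssim M^C|t-s|^{1/8}$, then for small $\kappa$ the norm of $f$ in $C^\kappa([0,T];L^\infty)$ is $O(M^{C'\kappa}E)$ in every $L^p$.

Finally, set $g_0=\mathbf 1_{\{0\}}$ and $g_j(n)=\langle n\rangle^{j-3}$ for $j=1,2,3$. Then $g_1*g_1\lesssim g_2$, and

$$\sum_{\substack{n_1+n_2+n_3=q\\ \max\langle n_i\rangle\sim L,\ \min\langle n_i\rangle\le L'}}\ \prod_ig_1(n_i)\lesssim\min(1,L'/L).\tag{8}$$

For (8), bound the factor of largest frequency by $CL^{-2}$ and sum over the other two frequencies. In particular $b_M\lesssim\log 2M$.

## 3. Gaussian estimates

Realize $\bar u$ as a stationary solution of (3) for $t\in\mathbb R$, driven by a two-sided $W$. Let $v_0\sim\mathcal N(0,\Pi)$ be independent of $(\bar u,W)$, and start (2) from $(\bar u(0),v_0)$. Define

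$$Z(t)=\sqrt2\int_{-\infty}^te^{-(t-s)A}S_N\,dW(s),\qquad Q^M=Z_M^2-a_M,\qquad X^M=Z_M^3-3a_MZ_M.$$

Write $Q=Q^\infty$ and $X=X^\infty$. Let $V$ and $Y$ be the stationary solutions of
$$(\partial_t+A)V=\Pi Q,\qquad(\partial_t+A)Y=\Pi X.$$

The Gaussian space generated by $(W,v_0)$ splits orthogonally according to spatial frequency. For $a\in\{1,2,3\}$, we say that a field $F$ in the $a$-th Wiener chaos has **type $a$** if:

- the kernel of $\hat F(n)$ is a sum of components with frequencies $n_1+\dots+n_a=n$, each of norm $\lesssim\prod_i\langle n_i\rangle^{-1}$;
- $\mathbb E|\hat F(n)|^2\lesssim g_a(n)$.

The second condition follows from the first when $a\le2$. Bounded multipliers preserve type. By hypercontractivity, type $a$ implies $\|\Delta_kF(x)\|_{L^p}\lesssim k^{a/2}$.

The field $Z$ has type 1, and $Q^M$ and $AV$ have type 2. By (8), $X^M/\sqrt{\log2M}$ has type 3.

The field $AY$ also has type 3. Indeed, the $(n_1,n_2,n_3)$ component of $\hat Y(n)$ has variance at most
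$$C\langle n\rangle^{-2}\Big(\langle n\rangle^2+\sum_i\langle n_i\rangle^2\Big)^{-1}\prod_ig_1(n_i),$$
and its time derivative has variance at most $C\prod_ig_1(n_i)$. Summing with (8) gives
$$\mathbb E|\hat Y(n)|^2\lesssim\langle n\rangle^{-4},\qquad\mathbb E|\hat Y(t,n)-\hat Y(s,n)|^2\lesssim|t-s|\langle n\rangle^{-2}.$$

Similarly, the bound $1-e^{-x}\le x^{1/4}$ shows that the Fourier coefficients of $Z$ and $Q^M$ have increments of variance $O(|t-s|^{1/4})$. Hence (S) applies to the dyadic blocks of $Z,Q^M,V,Y$ and to their products.

We estimate products by the product formula for multiple Wiener integrals. A contraction pairs opposite frequencies and does not increase Hilbert norms. Different values of the uncontracted frequencies give orthogonal tensors. We may therefore sum contracted frequencies in $\ell^1$ and the others in $\ell^2$.

In particular, let $F,F'$ have types $a\le2$ and $b\le3$. The term with $j$ contractions in $\sum_{n+n'=q}h(n,n')\hat F(n)\hat F'(n')$ has second moment at most

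$$C\sum_{n+n'=q}g_{a-j}(n)g_{b-j}(n')\Big(\sum_lg_j(l)\,|h(n+l,n'-l)|\Big)^2.\tag{9}$$

**Lemma 3.** Let $F,F'$ have types $(a,b)\in\{(1,3),(2,2),(2,3)\}$ and spectra in $\{|n|\lesssim M\}$. Let $[FF']_{\ge2}$ be the sum of the chaos components of order at least two. Then
$$\Delta_k[FF']_{\ge2}=\mathcal O\big(M^{(a+b)/2}\,k/M\big).$$

*Proof.* It suffices to bound (9) by $CM^{a+b-2}\langle q\rangle^{-1}$ for $|q|\lesssim M$ and $j=0,1$, with $h=\mathbf 1_{|n|\lesssim M}$.

For $j=0$ the sum is $O(M^{a+b-3})$. For $j=1$ the inner sum is $O(M\min(1,M^2/|n|^2))$. If $a+b=4$, this gives $M^2\langle q\rangle^{-1}$. If $(a,b)=(2,3)$, we use $g_2(q-n)\min(1,M/|n|)\lesssim Mg_1(q-n)$ and obtain $M^3\langle q\rangle^{-1}$. ∎

**Lemma 4.** Uniformly in $M\le\infty$, the suprema over $[0,T]$ of

$$\|Z\|_{-1/2-\kappa},\quad\|Q^M\|_{-1-\kappa},\quad\|Y\|_{1/2-\kappa},\quad\|V\|_{1-\kappa},$$
$$\|Z_M\circ Y_M\|_{-\kappa},\quad\|Q^M\circ V_M-\tfrac23b_M\|_{-\kappa},\quad\|Q^M\circ Y_M-2b_MZ\|_{-1/2-\kappa}$$

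have bounded moments of all orders. So does $\|Y\|_{C^{1/8}([0,T];L^\infty)}$. For $k\lesssim M$,

$$\sup_{t\le T}|\Delta_k(Q-Q^M)|_\infty=\mathcal O(k^{3/2}M^{-1/2}).\tag{10}$$

*Proof.* The first line and the time regularity of $Y$ follow from the bounds above. The Fourier coefficients of $Q-Q^M$ have variance $O(1/M)$, which gives (10).

Write $f\circ g=\sum_L\Delta_Lf\,\tilde\Delta_Lg$, where $\tilde\Delta_L$ is supported at frequencies of size $L$. By Lemma 3, the chaos components of order at least two in the $L$-th terms of the three resonant products have $k$-th blocks of sizes $k/L$, $k/L$ and $kL^{-1/2}$. These are summable over $L\gtrsim k$ and give the stated regularities.

It remains to treat chaos orders zero and one. Symmetrizing in the three frequencies gives

$$\mathbb E[Q^M\circ V_M]=2\sum_{n_1+n_2+n_3=0}\frac{\prod_i(S_M\Pi)(n_i)}{\langle n_1\rangle^2\langle n_2\rangle^2\sum_i\langle n_i\rangle^2}=\tfrac23b_M.$$

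The first-chaos part of $\Delta_LQ^M\,\tilde\Delta_LY_M$ has Fourier coefficients $3\int_0^\infty\varphi_L(s,q)\hat Z(t-s,q)\,ds$, where

$$\varphi_L(s,q)=2\sum_{n_1+n_2+n_3=q}\frac{\Delta_L(n_1+n_2)\tilde\Delta_L(n_3)}{\langle n_1\rangle^2\langle n_2\rangle^2}\prod_i(S_M\Pi)(n_i)e^{-s\langle n_i\rangle^2}.$$

We have $\sum_L\int_0^\infty\varphi_L(s,0)\,ds=\frac23b_M$ and $|\varphi_L|\lesssim L^2e^{-csL^2}$. Differentiating the factors that depend on $n_3$ gives $|\varphi_L(s,q)-\varphi_L(s,0)|\lesssim|q|Le^{-csL^2}$. Also
$$\|\hat Z(t-s,q)-\hat Z(t,q)\|_{L^2}\lesssim\min(\langle q\rangle^{-1},s^{1/2}).$$
After subtracting $3Z\int_0^\infty\varphi_L(s,0)\,ds$, the $k$-th block therefore has size $k^{1/2}\min(1,k/L)$. Apply (S) and sum over $L$. ∎

## 4. The field at equilibrium

In this section $0<\kappa\le10^{-3}$. Let $\Xi\ge1$ bound the norms in Lemma 4, both for the value of $M$ in use and for $M=\infty$.

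**Lemma 5.** For $0<t\le T$,

$$\|\mathcal IS_M\Pi(f\prec Q)(t)-(f\prec V_M)(t)\|_{1+2\kappa}\lesssim\Xi\Big(t^{-2\kappa}\|f(t)\|_{4\kappa}+\int_0^t\frac{|f(t)-f(s)|_\infty}{(t-s)^{1+2\kappa}}\,ds\Big),\tag{11}$$

$$\|Q^M\circ g+2\lambda b_Mf\|_{-\kappa}\lesssim\Xi^2\big(\|f\|_{4\kappa}+\|g+3\lambda f\prec V_M\|_{1+2\kappa}\big).\tag{12}$$

*Proof.* In the integral defining $\mathcal I$, replace $f(s)$ by $f(t)$. By (P1) and heat smoothing, the error is bounded by the integral term in (11).

Next commute $e^{-(t-s)A}S_M\Pi$ with $f(t)\prec$. By (P3) with $\sigma=2-\kappa$, the error is at most $C\Xi(t-s)^{-1+\kappa/2}\|f(t)\|_{4\kappa}$, which is integrable in $s$.

What remains is $f(t)\prec(V_M(t)-e^{-tA}V_M(0))$. Since $\|e^{-tA}V_M(0)\|_{1+2\kappa}\lesssim\Xi t^{-2\kappa}$, this proves (11).

For (12), write $g=-3\lambda f\prec V_M+g^\sharp$. Apply (P1) to $Q^M\circ g^\sharp$ and (P2) to the other term. Then use the bound on $Q^M\circ V_M-\frac23b_M$. ∎

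Define $w$, $r$ and $r^\sharp$ by
$$\bar u=Z+w,\qquad w=-\lambda Y+r,\qquad r^\sharp=r+3\lambda w\prec V.$$

**Proposition 6.** The quantity
$$\sup_{t\le T}\big(\|r\|_{1-\kappa}+\|r^\sharp\|_{1+2\kappa}\big)+\|r\|_{C^{3\kappa}([0,T];L^\infty)}$$
has moments of all orders bounded uniformly in $N$. Consequently so does $\sup_{t\le T}\|w\|_{1/2-\kappa}$.

*Proof.* Expanding (3) gives $(\partial_t+A)r=-\Pi(3\lambda w\prec Q+F)$, where

$$F=3\lambda Q\prec w+3\lambda(Q\circ r+2\lambda b_\infty w)-3\lambda^2(Q\circ Y-2b_\infty Z)+3\lambda Zw^2+\lambda w^3+m_N\bar u.\tag{13}$$

Put $\sigma=\frac12+2\kappa$. For $h\le1$, let $\mathcal M(h)$ be the supremum over $0<s<t\le h$ of

$$t^{\frac{\sigma+4\kappa}2}\|r(t)\|_{4\kappa}+t^{\frac{\sigma+1-\kappa}2}\|r(t)\|_{1-\kappa}+t^{\frac{\sigma+1+2\kappa}2}\|r^\sharp(t)\|_{1+2\kappa}+s^{\frac\sigma2+3\kappa}\frac{|r(t)-r(s)|_\infty}{(t-s)^{3\kappa}}.$$

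Since $N$ is finite, $r$ is $C^1$ in time. Thus $\mathcal M$ is continuous and $\mathcal M(0+)=0$.

The products $ZY$ and $ZY^2$ are bounded in $\mathcal C^{-1/2-\kappa}$ by $C\Xi^3$. For the second, write $Y^2=2Y\prec Y+Y\circ Y$ and use (P2). Hence
$$\|Zw^2\|_{-\sigma}\lesssim\Xi^3(1+|r|_\infty)(1+\|r\|_\sigma).$$
Together with (P1), (12) and interpolation, this gives, for $t\le h$,

$$\|F(t)\|_{-\sigma}\lesssim t^{-4/5}(\Xi+\mathcal M)^C,\qquad\|(w\prec Q)(t)\|_{-1-\kappa}\lesssim t^{-3/10}(\Xi+\mathcal M)^C.$$

The right side of (11) with $f=w$ also obeys the second bound.

If $\|f(t)\|_\beta\le t^{-\theta}$ with $0\le\theta<1$, then $\|\mathcal If(t)\|_\alpha\lesssim t^{1-\theta-(\alpha-\beta)/2}$ for $0\le\alpha-\beta\le2$. Apply this to Duhamel's formula for $r$, using (11) for $r^\sharp$. For the time increment, restart at $s$ and use $|(e^{-(t-s)A}-1)r(s)|_\infty\lesssim(t-s)^{3\kappa}\|r(s)\|_{6\kappa}$. We obtain

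$$\mathcal M(h)\lesssim\|r(0)\|_{-\sigma}+h^{1/5}(\Xi+\mathcal M(h))^C.$$

By continuity, there is $c>0$ with the following property for small $h$. If $\Xi+\|r(0)\|_{-\sigma}\le h^{-c}$, then the unweighted norms on $[h,3h]$ are at most $h^{-C}$.

Apply this from every starting time in $h\mathbb Z\cap[-1,T]$. By stationarity, (4) and Lemma 4, the probability that any of these conditions fails is $O(h^p)$ for every $p$. This tail bound proves the proposition. ∎

**Corollary 7.** At a fixed time, for $M<\infty$,

$$R_M(\bar u)=\lambda X^M+3\lambda w_M\prec Q^M+\mathcal O_{-1/2}(1),\qquad\Delta_kR_M(\bar u)=\mathcal O(k^{3/2}).\tag{14}$$

*Proof.* The remaining terms are constant multiples of
$$Q^M\prec w_M,\quad Q^M\circ r_M,\quad Q^M\circ Y_M,\quad Z_Mw_M^2,\quad w_M^3,\quad(6\lambda^2b_M+m_N)\bar u_M.$$
All have spectrum in $\{|n|\le6M\}$, so raising a regularity exponent by $\kappa$ costs only $CM^\kappa$. Now use (P1), Lemma 4, Proposition 6 and $b_M\lesssim\log2M$. ∎

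## 5. Averaging the nonlinearity in time

Let $(u,v)$ be the stationary solution of (2). We allow $\varepsilon=0$, meaning $u=\bar u$ and $\varepsilon v=0$. Put
$$G_M=R_{2M}(u)-R_M(u).$$
Then $G_M=0$ for $M\ge2N$, and $R(u)=R_M(u)+\sum_{L\ge M}G_L$.

**Theorem 8.** There is an absolute constant $c_0\in(0,\frac1{100})$ such that the following hold uniformly in $\varepsilon\in[0,1]$ and $N$. For all $p<\infty$, $q\in\mathbb Z^3$ and $t\le1$,

$$\Big\|\int_0^t\hat G_M(s,q)\,ds\Big\|_{L^p}\lesssim\langle q\rangle^2M^{-c_0}.\tag{15}$$

If $\varepsilon M\le1$, $k\le M^{3/5}$ and $t\le k^{-2}$, then

$$\int_0^t\Delta_kG_M\,ds=\mathcal O(k^{-11/10}M^{-c_0}).\tag{16}$$

Moreover,

$$\|\hat u(t,n)-\hat u(s,n)\|_{L^p}+\varepsilon\|\hat v(t,n)-\hat v(s,n)\|_{L^p}\lesssim\langle n\rangle^3|t-s|^{1/2}.\tag{17}$$

*Proof.* At each time, $(u,v)$ has the law of $(\bar u(0),v_0)$. In fixed-time estimates we may therefore write $u=Z+w$ and use Sections 3 and 4.

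By (14), estimates (15) and (16) hold for bounded $M$, and (15) holds when $|q|>\frac12M^{3/5}$. So assume that $M<2N$ is large, $k\le M^{3/5}$ and $|q|\le\frac12M^{3/5}$. For a small absolute constant $\delta>0$, set

$$\Lambda=M^\delta,\qquad\tau=\Lambda(M^{-2}+\varepsilon M^{-1}).$$

**Step 1: the linear flow.** For $z=\langle n\rangle^2$, define multipliers $\alpha_\ell,\beta_\ell$ by

$$\partial_\ell\alpha=-z\beta,\qquad\varepsilon^2\partial_\ell\beta=\alpha-\beta,\qquad\alpha_0=1,\quad\beta_0=0.\tag{18}$$

For $\varepsilon=0$, set $\alpha_\ell=\beta_\ell=e^{-\ell z}$. Then

$$\alpha_\ell^2+\varepsilon^2z\beta_\ell^2\le\min\big(1,\ Ce^{-c\ell\min(z,\varepsilon^{-2})}\big).\tag{19}$$

Indeed, the left side $E$ satisfies $E'=-2z\beta^2$. With $\omega=\frac12\min(z,\varepsilon^{-2})$, the function $E-\omega\varepsilon^2\alpha\beta$ lies between $\frac34E$ and $\frac54E$, and its derivative is at most $-\omega E/2$.

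The second equation in (18) and $|\alpha|\le1$ give $|\beta_\ell|\le B:=\min(1,2\tau/\varepsilon^2)$ for $\ell\le2\tau$. Considering $\varepsilon M\le1$ and $\varepsilon M>1$ separately, we find
$$\tau B\lesssim\Lambda^2M^{-2}.$$
Duhamel's formula gives $\partial_z\alpha=-\beta*\alpha$ and $\partial_z\beta=-\beta*\beta$, with convolution in $\ell$. Each $z$-derivative thus costs at most $C\Lambda^2M^{-2}$.

Let $S\in\{S_M,S_{2M}\}$ and $\ell\le2\tau$. It follows that the symbols $\psi=S\alpha_\ell$ and $\psi=B^{-1}S\beta_\ell\Pi$, and their kernels $\check\psi$, satisfy

$$|\partial^j\psi|\lesssim(\Lambda^2/M)^{|j|},\qquad\int_{\mathbb R^3}|\check\psi(y)|(1+M|y|)\,dy\lesssim\Lambda^C.\tag{20}$$

Put $U_\ell=\alpha_\ell u+\varepsilon\beta_\ell v$. At a fixed time, $SU_\ell=\zeta+\tilde w$, where
$$\zeta=S(\alpha_\ell Z+\varepsilon\beta_\ell v),\qquad\tilde w=S\alpha_\ell w.$$
By (19), $\zeta$ has type 1. By (20), $\|\tilde w\|_{1/2-\kappa}\lesssim\Lambda^C\|w\|_{1/2-\kappa}$. Wick powers of $SU_\ell$ are taken with respect to the deterministic variance $a(\ell)=\mathbb E\zeta(x)^2$.

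**Step 2: the corrector.** Define

$$H_\ell={:}(S_{2M}U_\ell)^3{:}-{:}(S_MU_\ell)^3{:},$$
$$J_\ell f=3\,{:}(S_{2M}U_\ell)^2{:}\,S_{2M}\beta_\ell f-3\,{:}(S_MU_\ell)^2{:}\,S_M\beta_\ell f.$$

Equations (2) and (18) give
$$dU_\ell=\partial_\ell U_\ell\,dt+\beta_\ell\big(-\Pi R(u)\,dt+\sqrt2\,S_N\,dW\big).$$
The quadratic variation of $SU_\ell(x)$ has density $2\sum_nS^2\beta_\ell^2\Pi=-a'(\ell)$. The Itô correction therefore equals the term obtained by differentiating the Wick constant in $\ell$. Hence
$$dH_\ell=\partial_\ell H_\ell\,dt+J_\ell\big(-\Pi R(u)\,dt+\sqrt2\,S_N\,dW\big).$$

Let $\theta(\ell)=\min(1,2-\ell/\tau)$ on $[0,2\tau]$, and set
$$\Psi=\int_0^{2\tau}\theta H_\ell\,d\ell,\qquad J=\int_0^{2\tau}\theta J_\ell\,d\ell,\qquad\bar H=\frac1\tau\int_\tau^{2\tau}H_\ell\,d\ell.$$
Let $M'=M^D$, where the large integer $D$ is chosen in Step 6. Integrating by parts in $\ell$ gives

$$\begin{aligned}\int_0^tH_0\,ds={}&\Psi(0)-\Psi(t)+\sqrt2\int_0^tJS_N\,dW-\int_0^tJ\Pi R_{M'}(u)\,ds\\&+\int_0^t\bar H\,ds-\sum_{L\ge M'}\int_0^tJ\Pi G_L\,ds.\end{aligned}\tag{21}$$

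On the other hand,

$$\Delta_kG_M=\lambda\Delta_k\big(H_0+6\lambda(b_{2M}-b_M)u\big).\tag{22}$$

We estimate the terms of (21) in turn. Losses $(M')^\kappa$ are absorbed in $\mathcal O$.

**Step 3: boundary and martingale terms.** Expand
$${:}(SU_\ell)^3{:}={:}\zeta^3{:}+3\,{:}\zeta^2{:}\,\tilde w+3\zeta\tilde w^2+\tilde w^3.$$
The $k$-th block of the first term is $\mathcal O(k^{3/2})$. By (P1), the other terms are $\mathcal O_{-1/2}(\Lambda^CM^{1/2})$.

Also ${:}(SU_\ell)^2{:}=\mathcal O(\Lambda^CM)$, so the operator norm of $J$ on $L^2(\mathbb T^3)$ is $\mathcal O(\Lambda^CM^{-1})$. The kernel of $\Delta_k$ has $L^2$ norm $O(k^{3/2})$. With the Burkholder–Davis–Gundy inequality we obtain

$$\Delta_k\Psi=\mathcal O(\Lambda^C\tau M^{9/10}),\qquad\Delta_k\int_0^tJS_N\,dW=\mathcal O(\Lambda^Ct^{1/2}k^{3/2}M^{-1}).\tag{23}$$

**Step 4: the quintic term cancels the counterterm.** Let $\psi=B^{-1}S\beta_\ell\Pi$. We first claim that

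$$\psi R_{M'}(u)=\lambda\,\psi X^{M'}+3\lambda w\,\psi Q^{M'}+\mathcal O(\Lambda^CM^{1/2}).$$

By (14) and (20), it suffices to estimate $\psi(w_{M'}\prec Q^{M'})-w\,\psi Q^{M'}$. At a point $x$, this equals
$$\sum_{L\lesssim M}\int\check\psi(y)\big(w_{L/8}(x-y)-w(x)\big)\Delta_LQ^{M'}(x-y)\,dy,$$
where $w_{L/8}=0$ for $L<8$. The bracket is at most $C\|w\|_{1/2-\kappa}(L^{-1}+|y|)^{1/2-\kappa}$. By (20), the $L$-th term is $\mathcal O(\Lambda^CL^{1/2})$, and the claim follows.

Multiplying by ${:}(SU_\ell)^2{:}={:}\zeta^2{:}+2\zeta\tilde w+\tilde w^2$ gives

$${:}(SU_\ell)^2{:}\,\psi R_{M'}(u)=\lambda\,{:}\zeta^2{:}\,\psi X^{M'}+3\lambda w\,{:}\zeta^2{:}\,\psi Q^{M'}+2\lambda\tilde w\,\zeta\,\psi X^{M'}+\mathcal O(\Lambda^CM^{3/2}).$$

Apply Lemma 3 to the three Gaussian products. For the first, the part $[\,\cdot\,]_{\ge2}$ has $k$-th block $\mathcal O(kM^{3/2})$. For the other two it is $\mathcal O_{-1/4}(M^{7/4})$. Up to a factor $\Lambda^C$, this bound survives multiplication by $w$ or $\tilde w$.

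The only remaining chaos components are $6\lambda\,\mathsf dZ$ from the first product and $6\lambda\,\mathsf d(0)w$ from the second. Here $\mathsf d$ is the multiplier

$$\mathsf d(q)=\sum_{n_1,n_2}\frac{(S\Pi\alpha_\ell)(n_1)}{\langle n_1\rangle^2}\,\frac{(S\Pi\alpha_\ell)(n_2)}{\langle n_2\rangle^2}\,\psi(q-n_1-n_2).$$

By (20), $|\mathsf d(q)-\mathsf d(0)|\lesssim\Lambda^2M|q|$. Thus $\Delta_k(\mathsf d-\mathsf d(0))Z=\mathcal O(\Lambda^2Mk^{3/2})$. Altogether,

$$\Delta_k\big({:}(SU_\ell)^2{:}\,\psi R_{M'}(u)-6\lambda\,\mathsf d(0)u\big)=\mathcal O(\Lambda^Ck^{3/4}M^{7/4}).$$

The constant is an exact derivative. Set
$$b_M(\ell)=\sum_{n_1+n_2+n_3=0}\prod_i\frac{(S_M\Pi\alpha_\ell)(n_i)}{\langle n_i\rangle^2},\qquad\text{so that }b_M(0)=b_M.$$
The relation $\beta_\ell=-\partial_\ell\alpha_\ell/\langle n\rangle^2$ and symmetry give $3B\,\mathsf d(0)=-b_M'(\ell)$ for $S=S_M$, and likewise for $S_{2M}$. This fluctuation–dissipation identity explains why one counterterm works for every $\varepsilon$.

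Multiply the last estimate by $3B\theta(\ell)$, integrate in $\ell$, and subtract the two choices of $S$. With $\bar b=\frac1\tau\int_\tau^{2\tau}(b_{2M}(\ell)-b_M(\ell))\,d\ell$, we obtain

$$\Delta_k\big(J\Pi R_{M'}(u)-6\lambda(b_{2M}-b_M-\bar b)u\big)=\mathcal O(\Lambda^Ck^{3/4}M^{-1/4}).\tag{24}$$

**Step 5: $\bar H$ and $\bar b$ are small.** Put $\phi_0=u$, $\phi_1=A^{-1/2}v$, $\alpha^0_\ell=\alpha_\ell$ and $\alpha^1_\ell=\varepsilon\langle n\rangle\beta_\ell$. Then

$$\hat{\bar H}(q)=\sum_{\iota\in\{0,1\}^3}\ \sum_{n_1+n_2+n_3=q}h_\iota(n_1,n_2,n_3)\ {:}\prod_i\hat\phi_{\iota_i}(n_i){:},$$

$$h_\iota=\Big(\prod_iS_{2M}(n_i)-\prod_iS_M(n_i)\Big)\frac1\tau\int_\tau^{2\tau}\prod_i\alpha_\ell^{\iota_i}(n_i)\,d\ell.$$

The function $h=\max_\iota|h_\iota|$ is at most 1 and is supported where $M<\max_i|n_i|\le4M$. Let
$$\Theta(q)=\sum_{n_1+n_2+n_3=q}h(n_1,n_2,n_3)\prod_ig_1(n_i).$$
Note that $|\bar b|\le\Theta(0)$.

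*Damped case: $\varepsilon M\le\Lambda^{1/2}$.* Here $\tau\min(M^2,\varepsilon^{-2})\ge\Lambda^{1/2}$. By (19), $h\lesssim e^{-c\Lambda^{1/2}}$. Thus $\bar H$ and $\bar b$ are $\mathcal O(M^{-10})$.

*Oscillatory case: $\varepsilon M>\Lambda^{1/2}$.* Put $\vartheta=\Lambda^{-1/10}$. We claim that $\Theta(q)\lesssim\vartheta$. Split the triples into three classes.

(a) Triples with $\min_i|n_i|\le\vartheta M$ contribute $O(\vartheta)$, by (8).

(b) Suppose all $|n_i|>\vartheta M$, and $\big|\pm|n_1|\pm|n_2|\pm|n_3|\big|\le\vartheta^4M$ for some choice of signs. Let $|n_3|$ be the largest. Then $\big||n_1|+|n_2|-|n_3|\big|\le\vartheta^4M$. Since $|q|\le\vartheta^4M$,
$$2\big(|n_1||n_2|-n_1\cdot n_2\big)=(|n_1|+|n_2|)^2-|n_1+n_2|^2\lesssim\vartheta^4M^2.$$
The angle between $n_1$ and $n_2$ is therefore $O(\vartheta)$. For fixed $n_1$, the sum of $g_1(n_2)$ over this cone, with $\vartheta M<|n_2|\le4M$, is $O(\vartheta^2M)$. Since $g_1(n_3)\le M^{-2}$, this class contributes $O(\vartheta^2)$.

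(c) For the remaining triples, $\varepsilon\langle n_i\rangle\ge1$. With $\nu=(\langle n\rangle^2-\frac1{4\varepsilon^2})^{1/2}$, the solution of (18) is
$$\alpha_\ell=e^{-\ell/2\varepsilon^2}\Big(\cos\frac{\nu\ell}\varepsilon+\frac{\sin(\nu\ell/\varepsilon)}{2\varepsilon\nu}\Big),\qquad\beta_\ell=e^{-\ell/2\varepsilon^2}\,\frac{\sin(\nu\ell/\varepsilon)}{\varepsilon\nu}.$$
Thus $\prod_i\alpha^{\iota_i}_\ell(n_i)$ is a combination, with bounded coefficients, of the functions
$$\exp\Big(-\frac{3\ell}{2\varepsilon^2}+\frac{i\ell}\varepsilon(\pm\nu_1\pm\nu_2\pm\nu_3)\Big).$$
We have $|\nu_i-|n_i||\le1+\varepsilon^{-1}\le2M\Lambda^{-1/2}\ll\vartheta^4M$. Hence $|\pm\nu_1\pm\nu_2\pm\nu_3|\ge\vartheta^4M/2$. Integration in $\ell$ gives $h\lesssim\varepsilon/(\tau\vartheta^4M)\le\vartheta$. By (8), this proves the claim.

Now substitute $u=Z+w$ in $\hat{\bar H}(q)$ and sort the terms by the number of factors $w=r-\lambda Y$.

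*No factor $w$.* The second moment is $O(\Theta)$.

*One factor $r$.* The term has the form $\sum_{|n_3|\le4M}\hat r(n_3)\Upsilon(n_3)$. Here $\Upsilon$ lies in the second chaos and $\mathbb E\sum\langle n_3\rangle^{-2}|\Upsilon(n_3)|^2\lesssim\Theta$. Since $\|r_{4M}\|_{H^1}=\mathcal O(1)$, Cauchy–Schwarz and hypercontractivity give the bound $\mathcal O(\Theta^{1/2})$.

*One factor $Y$.* By the summation rule preceding (9), the terms with zero, one and two contractions have second moments bounded by constants times
$$\sum h^2g_1(n_1)g_1(n_2)\langle n_3\rangle^{-4},\qquad\sum_{n_1}g_1(n_1)g_2(q-n_1)\Big(\sum_{n_2}h\,g_1(n_2)g_1(n_3)\Big)^2,\qquad\Theta^2,$$
where $n_3=q-n_1-n_2$. The inner sum in the middle expression is bounded, so all three are $O(\Theta)$.

*Two or three factors $w$.* Since $|q|\le M/4$, at least two of the three frequencies exceed $3M/8$. After splitting $w=w_{M/8}+w^{\rm hi}$, only terms containing a factor $w^{\rm hi}$ survive. We estimate these in physical space, for each $\ell$ and $S$.

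Terms with three factors $w$ are $\mathcal O(\Lambda^CM^{-1/2})$. For terms with two, we have
$$\zeta\,S\alpha_\ell r^{\rm hi}=\mathcal O(\Lambda^CM^{-1/2}),\qquad\zeta\,S\alpha_\ell Y^{\rm hi}=\mathcal O_{-1/4}(M^{-1/4}).$$
The second bound follows from Lemma 3, because $M^2Y^{\rm hi}$ has type 3. The remaining factor is $\mathcal O_{1/3}(\Lambda^C)$, so (P1) applies.

In the oscillatory case we conclude that

$$|\hat{\bar H}(q)|+|\bar b\,\hat u(q)|=\mathcal O\big(\langle q\rangle(\Lambda^{-1/20}+\Lambda^CM^{-1/4})\big).\tag{25}$$

Now fix $\delta\le\frac1{100}$ so small that every factor $\Lambda^{C+1}$ arising above is at most $M^{1/100}$. Set $c_0=\delta/30$.

**Step 6: finer scales and closure.** Fix $p\ge2$ and define
$$\Gamma=1+\sup_{L,\ n,\ t\le1}L^{c_0}\langle n\rangle^{-2}\Big\|\int_0^t\hat G_L(s,n)\,ds\Big\|_{L^p}.$$
This is finite because $N$ is finite. The inequality $\|\cdot\|_{L^{2p}}\le\|\cdot\|_{L^p}^{1/3}\|\cdot\|_{L^{4p}}^{2/3}$ and (14) give

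$$\Big\|\int_0^t\hat G_L(s,n)\,ds\Big\|_{L^{2p}}\lesssim\Gamma^{1/3}\langle n\rangle^2L^{-c_0/4}.\tag{26}$$

The process $\rho=u+\varepsilon v$ satisfies $d\rho=-(Au+\Pi R(u))\,dt+\sqrt2\,S_N\,dW$. Split $R(u)$ at any scale $L$ and use (4), (14) and (26). For $h\le1$,

$$\|\hat\rho(h,n)-\hat\rho(0,n)\|_{L^{2p}}\lesssim\langle n\rangle^3\big(h^{1/2}+hL^\kappa+\Gamma^{1/3}L^{-c_0/4}\big).\tag{27}$$

Since $\varepsilon^2\partial_tu+u=\rho$, a two-sided stationary version satisfies $u(t)=\int_0^\infty e^{-s}\rho(t-\varepsilon^2s)\,ds$. Hence (27) also holds for $u$, and then for $\varepsilon v$.

The Fourier matrix of $J\Pi$ has $O(M^6)$ nonzero entries $j_{q,n}$. Each is a quadratic polynomial, with coefficients $O(M^C)$, in the modes of $(u,\varepsilon v)$ of frequency at most $4M$. So all their $L^p$ norms, for any finite exponent, are $O(M^C)$. Take $h=L^{-c_0/8}$. By (27) and Hölder's inequality,
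$$\|j_{q,n}(s)-j_{q,n}(s')\|_{L^{3p/2}}\lesssim M^C\Gamma^{1/3}L^{-c_0/16}\qquad\text{for }|s-s'|\le h.$$

Divide $[0,t]$ into $O(1/h)$ intervals of length at most $h$, and freeze $J$ on each. Use (26) for the frozen terms, and (14) in $L^{3p}$ for the errors. This gives

$$\Big\|\,\Big|\int_0^tJ\Pi G_L\,ds\Big|_\infty\Big\|_{L^p}\lesssim M^C\Gamma^{1/3}\big(h^{-1}L^{-c_0/4}+L^{\kappa-c_0/16}\big)\lesssim M^C\Gamma^{1/3}L^{-c_0/20}.$$

Choose $D$ so large that the sum over $L\ge M^D$ is $O(\Gamma^{1/3}M^{-2})$.

Insert this bound and (23)–(25) into (21) and (22), using $\tau\le2\Lambda/M$. The terms containing $b_{2M}-b_M$ cancel, and we obtain
$$\Gamma\le C+C\Gamma^{1/3}.$$
Hence $\Gamma\lesssim1$, which is (15). Taking $L\sim h^{-2/c_0}$ in (27) gives (17).

For (16), we are in the damped case and $\tau\le2\Lambda M^{-2}$. Up to factors $M^{1/100}$, the boundary, martingale and quintic errors are
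$$M^{-11/10},\qquad k^{1/2}M^{-1},\qquad k^{-5/4}M^{-1/4}.$$
For $k\le M^{3/5}$, each is at most $k^{-11/10}M^{-1/25}$. All other terms are $\mathcal O(M^{-2})$. ∎

## 6. Proof of Theorem 1

Subtracting (3) from the equation for $u+\varepsilon v$ gives $u-\bar u=\mathsf e+\eta$, where

$$\mathsf e(t)=-\varepsilon v(t)+\varepsilon e^{-tA}v(0)+\varepsilon\,\mathcal IAv(t),\qquad\eta=-\mathcal I\Pi\big(R(u)-R(\bar u)\big).$$

We show that $\eta$ is small in $L^\infty$. The rate then comes from $\mathsf e$.

**Step 1: a priori bounds.** For any $f$, integration by parts gives

$$\mathcal If(t)=e^{-tA}\int_0^tf+\int_0^tAe^{-(t-s)A}\Big(\int_s^tf\Big)ds.\tag{28}$$

To estimate $\Delta_k\eta$, split $R$ at a scale $M$ equal to a large fixed power of $k$. By (14), the contribution of $R_M$ is $O(k^{-1/2+\kappa})$ in $L^p$. By (15) and (28), the rest is $O(k^7M^{-c_0})$.

Since $v(t)\sim\mathcal N(0,\Pi)$, we also have $\|\Delta_k\mathsf e(t,x)\|_{L^p}\lesssim\varepsilon k^{3/2}$. Estimate (17) allows us to apply (S) to $u$, $\bar u$, $\mathsf e$ and hence $\eta$. Therefore

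$$\Big\|\sup_{t\le T}\big(\|\eta\|_{1/2-\kappa}+\|u\|_{-1/2-\kappa}+\|\bar u\|_{-1/2-\kappa}\big)\Big\|_{L^p}\lesssim1,\tag{29}$$

$$\Big\|\sup_{t\le T}|\Delta_k\mathsf e|_\infty\Big\|_{L^p}\lesssim k^{1/2+\kappa}\min(1,\varepsilon^{1-\kappa}k).\tag{30}$$

Now suppose $k\le\min(M^{3/5},\varepsilon^{-c_0/20})$, $L\ge M$ and $t\le k^{-2}$. If $\varepsilon L\le1$, estimate (16) applies to $\int_0^t\Delta_kG_L$. If $\varepsilon L>1$, estimate (15) bounds this integral by $Ck^5L^{-c_0}\lesssim k^{-11/10}L^{-c_0/2}$.

By stationarity, integrating over $[s,t]$ instead costs a factor $1+k^2(t-s)$. This factor is absorbed by the heat semigroup in (28). Using (S) and summing over $L$, we get

$$\sup_{t\le T}\big|\Delta_k\mathcal I\big(R(u)-R_M(u)\big)\big|_\infty=\mathcal O(k^{-11/10}M^{-c_0/2}).\tag{31}$$

The same bound holds with $\bar u$ in place of $u$.

**Step 2: an approximate parabolic equation.** Let $K\sim\varepsilon^{-c_0/40}$ be dyadic, with $\varepsilon$ small, and put $y=\eta_K$. In this step $\mathcal O$ refers to the scale $K$ and includes the supremum over $[0,T]$.

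Expanding the cube gives
$$R_M(\bar u+\eta)-R_M(\bar u)=3\lambda\,\eta_M\prec Q^M+F^M,$$
where
$$\begin{aligned}F^M={}&3\lambda(Q^M\circ\eta_M+2\lambda b_M\eta_M)+3\lambda Q^M\prec\eta_M\\&+3\lambda(2Z_Mw_M+w_M^2)\eta_M+3\lambda\bar u_M\eta_M^2+\lambda\eta_M^3+m_N\eta_M.\end{aligned}$$
By (29), Lemma 4 and Proposition 6, $F^M=\mathcal O(M^{1/2})$ for $M\le K^2$.

Define $\mathcal E$ by

$$y=-\mathcal IS_K\Pi\big(3\lambda\,y\prec Q+F^K\big)+\mathcal E.\tag{32}$$

We claim that $\mathcal E=\mathcal O_{11/10}(K^{-c_0/2})$. Only blocks $k\le2K$ occur. For each, let $M$ be the smallest dyadic number with $M\ge\max(K,k^{5/3})$. Then $\Delta_k\mathcal E$ is obtained by applying $-\Delta_k\mathcal IS_K\Pi$ to the sum of four terms.

1. The term $(R-R_M)(u)-(R-R_M)(\bar u)$ is controlled by (31).
2. The term $R_M(u)-R_M(\bar u+\eta)$ is $\mathcal O(\varepsilon M^{5/2})=\mathcal O(K^{-1})$, by (29) and (30).
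3. The term $3\lambda(\eta_M\prec Q^M-y\prec Q)$ has $k$-th block
$$\mathcal O(k^{3/2}M^{-1/2}+kK^{-1/2})=\mathcal O(k^{9/10}K^{-1/10}),$$
by (10) and $\eta_M-y=\mathcal O(K^{-1/2})$.
4. The term $F^M-F^K$ vanishes if $k\le K^{3/5}$. Otherwise it is $\mathcal O(k^{5/6})=\mathcal O(k^{9/10}K^{-1/25})$.

Since $\mathcal I$ gains $k^{-2}$, the claim follows.

The increments of $\mathcal E$ are $O(K^C|t-s|^{1/2})$ in every $L^p$, by (17) and (32). So (S) shows that, for a sufficiently small fixed $\kappa$,

$$\mathcal E_*:=\sup_{t\le T}\|\mathcal E\|_{11/10}+\|\mathcal E\|_{C^{3\kappa}([0,T];L^\infty)}\qquad\text{satisfies}\qquad\|\mathcal E_*\|_{L^p}\lesssim K^{-c_0/3}.\tag{33}$$

**Step 3: stability.** Let $\Xi$ be one plus the sum of the norms in Lemma 4 (for $M=K$ and $M=\infty$), Proposition 6 and (29). Its moments are bounded uniformly in $\varepsilon$ and $N$. Put
$$y^\sharp=y+3\lambda\mathcal IS_K\Pi(y\prec Q)=\mathcal E-\mathcal IS_K\Pi F^K,$$
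$$\mathcal M(t)=\sup_{s\le t}\big(\|y(s)\|_{3/4}+\|y^\sharp(s)\|_{1+2\kappa}\big)+\|y\|_{C^{3\kappa}([0,t];L^\infty)}.$$

Lemma 5 with $f=g=y$ gives, at time $t$,
$$\|Q^K\circ y+2\lambda b_Ky\|_{-\kappa}\lesssim\Xi^3t^{-2\kappa}\mathcal M(t).$$
The bound on $Z_K\circ Y_K$ gives $\|Z_Kw_K\|_{-1/2-\kappa}\lesssim\Xi^2$. Since $|y|_\infty\lesssim\Xi$, we have $\|y^2\|_{3/4}\lesssim\Xi\mathcal M$. Thus (P1) controls the other terms of $F^K$, and

$$\|F^K(t)\|_{-2/3}+\|(y\prec Q)(t)\|_{-1-\kappa}\lesssim\Xi^Ct^{-2\kappa}\mathcal M(t).$$

The operator $e^{-sA}$ has norm $O(s^{-9/10})$ both from $\mathcal C^{-2/3}$ to $\mathcal C^{1+2\kappa}$ and from $\mathcal C^{-1-\kappa}$ to $\mathcal C^{3/4}$. Also $\mathcal I$ maps $L^{20}_t\mathcal C^{-1-\kappa}$ to $C_t^{3\kappa}L^\infty$. Hölder's inequality in (32) therefore gives

$$\mathcal M(t)^{20}\lesssim\mathcal E_*^{20}+\Xi^C\int_0^ts^{-40\kappa}\mathcal M(s)^{20}\,ds.$$

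By Gronwall's lemma, $\mathcal M(T)\le Ce^{C\Xi^C}\mathcal E_*$. Moreover $|\eta-y|_\infty\lesssim\Xi K^{-1/3}$. Set $\gamma_0=c_0^2/400$. By (33) and the uniform moment bounds on $\Xi$,

$$\lim_{\varepsilon\to0}\ \sup_N\ \mathbb P\Big(\sup_{t\le T}|\eta(t)|_\infty>\varepsilon^{2\gamma_0}\Big)=0.\tag{34}$$

**Step 4: the rate.** For arbitrarily small $\kappa>0$, summing (30) over $k$ gives
$$\Big\|\sup_{t\le T}\|\mathsf e\|_{-1/2-\gamma}\Big\|_{L^p}\lesssim\varepsilon^{(1-\kappa)(\gamma-\kappa)}.$$
Together with (34), this proves (5).

For (6), we may assume $\kappa$ is small. Take $k\sim\varepsilon^{-1+\kappa/2}$. Since $v=\varepsilon\partial_tu$,
$$\varepsilon\,\mathcal IAv=\varepsilon^2A\big(u-e^{-tA}u(0)-A\mathcal Iu\big).$$
By (4), the $k$-th block of this term is $O(\varepsilon^2k^{5/2+\kappa/4})=o(\varepsilon k^{3/2})$ in $L^p$. The terms $\varepsilon e^{-TA}\Delta_kv(0)$ and $\Delta_k\eta(T)$ are also $o(\varepsilon k^{3/2})$.

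When $N\ge1/\varepsilon$, the variable $\varepsilon\Delta_kv(T,0)$ is Gaussian with standard deviation comparable to $\varepsilon k^{3/2}$. Hence, in probability, $\|u(T)-\bar u(T)\|_{-1/2-\gamma}$ is at least of order
$$\varepsilon k^{1-\gamma}\sim\varepsilon^{\gamma+\kappa(1-\gamma)/2}\gg\varepsilon^{\gamma+\kappa}.$$
This proves (6). ∎

## 7. Proof of Theorem 2

By (4), (17) and (S), the processes have uniformly bounded moments in spaces of time-Hölder functions with slightly better spatial regularity than stated. This gives tightness. Stationarity, the marginal law, the identity $v=\varepsilon\partial_tu$ and the independence of future Wiener increments from the past all pass to weak limits.

For fixed $M$, the map $R_M$ is a polynomial in finitely many modes, and its coefficients converge to those of $\mathcal R_M$. By Fatou's lemma, (15) holds for $\mathcal R_{2M}(u^\varepsilon)-\mathcal R_M(u^\varepsilon)$. Thus the limit in (7) exists in $L^p(\Omega;H^{-4})$.

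Replacing $R$ by $R_M$ in the integrated equation for $u+\varepsilon v$ creates an error $O(M^{-c_0})$ in that space, uniformly in $N$. Letting $N\to\infty$ and then $M\to\infty$ proves (7).

The identification of $\Phi$ is the usual convergence of spectral approximations; compare [CGW, §6.4]. In Lemma 4 with $M=\infty$, each dyadic term converges as $\Pi\to1$, and the bounds proved there are summable. So those fields converge to the standard renormalized diagrams [CC, MWX].

By Proposition 6, $(r,r^\sharp)$ is tight in slightly weaker norms. By (P2) and the proof of (12), the expression (13) is a continuous function of the diagrams and $(r,r^\sharp)$ in these norms. Hence $\Phi$ is a paracontrolled solution of the parabolic $\Phi^4_3$ equation with finite mass parameter $m$. Such a solution is uniquely determined by its initial value and noise [CC, MW].

Finally, the events in (5) and (6) are open. By the portmanteau theorem, their probabilities under any limit law are bounded by the suprema in Theorem 1. This proves the last assertion. ∎
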